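\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\Hom}{\mathrm{Hom}}

\title[Murphy's law for mirrors of Fano manifolds]
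{Branched covers and Murphy's law for Landau--Ginzburg mirrors of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Floer-theoretic mirrors of Fano manifolds obey a form of Murphy's law. The local systems on a monotone Lagrangian torus are stratified by the isomorphism type of the Floer cohomology ring. We show that the connected components of the resulting jump loci, for tori in Fano manifolds, are exactly the connected very affine varieties defined over $\overline{\Q}$. We also show that every hypersurface singularity defined over $\Q$, isolated or not, occurs up to suspension on the space of local systems with nonzero Floer cohomology. The examples are abelian covers of products of projective spaces, whose superpotentials we compute by counting holomorphic discs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
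\label{sec:intro}

According to Strominger--Yau--Zaslow \cite{SYZ}, and to its Fano version formulated by Auroux \cite{Aur}, the mirror of a Fano manifold $Y$ should be built in two steps:
\begin{enumerate}
\item its points are Lagrangian tori $L\subset Y$ equipped with rank one local systems;
\item it carries a function $W$, the superpotential, which counts holomorphic discs of Maslov index two with boundary on $L$.
\end{enumerate}
For a monotone torus $L$ this gives a Laurent polynomial $W_L$, viewed as one chart of the mirror. Its critical points are the local systems with nonzero Floer cohomology. The critical locus is therefore the part of the chart that the Fukaya category of $Y$ sees, and one would like to know what geometry it can have.

In dimension two the mirrors are very special. Lau--Lee--Lin \cite{LLL} obtain the mirror of a del Pezzo surface as a limit of hyperK\"ahler rotations and, in degree at least three, by gluing deformation spaces of Lagrangians. It is an open subset of a rational elliptic surface with trivial periods. The critical locus lies in the singular fibres, so it consists of points and rational curves. For the monotone fibre of a toric Fano manifold the critical points are isolated, although they can be degenerate, as Ostrover--Tyomkin \cite{OT} showed. Critical loci of positive dimension appear in the mirrors of Fano hypersurfaces, and in the graph potentials of Belmans--Galkin--Mukhopadhyay \cite{BGM}.

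There is a parallel question for ordinary cohomology. The loci where the cohomology of a rank one local system jumps can be arbitrary for a finite CW complex \cite{Wang}. For a smooth quasi-projective variety, they are finite unions of torsion translates of subtori \cite{Ara,BW}. Since Fano manifolds are so constrained, one might hope for a structure theorem of the second kind in Floer theory. We show that the loci where the Floer cohomology ring jumps satisfy no such theorem.

Let $L$ be a monotone Lagrangian torus in a Fano manifold. Put
\begin{align*}
\cM(L)&=\{\rho\in \Hom(\rH_1(L;\Z),\C^*) \mid \HF^*(L,\rho)\neq 0\},\\
\cM_k(L)&=\{\rho\in\cM(L)\mid \dim_{\C}\big(\HF^*(L,\rho)/\text{radical}\big)<2^k\}.
\end{align*}
These are Zariski closed sets, which we give their reduced structure. They are invariants of $L$ under Hamiltonian isotopy. The filtration of $\cM(L)$ by the \emph{jump loci} $\cM_k(L)$ records exactly the isomorphism type of the Floer cohomology ring (see \S\ref{sec:floer}). A variety, possibly reducible, is \emph{very affine} if it is isomorphic to a closed subvariety of an algebraic torus.

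\begin{theorem}[=Theorem \ref{thm:global}]
\label{main1}
A connected complex variety $V$ is isomorphic to a connected component of a jump locus $\cM_k(L)$, for some monotone Lagrangian torus $L$ in some Fano manifold, if and only if $V$ is very affine and can be defined over $\overline{\Q}$.
\end{theorem}

Every variety over $\overline{\Q}$ is covered by very affine open sets. Thus every birational type occurs, in every dimension. Our second result concerns the singularities of $\cM(L)$ itself.

\begin{theorem}[=Theorem \ref{thm:local}]
\label{main2}
Let $g\in\Q[z_1,\dots,z_d]$ be nonzero and let $z_0\in\C^d$ be a singular point of $\{g=0\}$, not necessarily isolated. There are a Fano manifold $Y$, a monotone Lagrangian torus $L\subset Y$, a point $\rho\in\cM(L)$ and an integer $c\geq 2$ such that, as analytic germs,
\[
(\cM(L),\rho)\cong\big(\{g(z)+w_1^2+\dots+w_c^2=0\},(z_0,0)\big).
\]
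\end{theorem}

As a consequence, every singularity of finite type over $\Q$ is a retract of a germ of the singular subscheme of some $\cM(L)$ (Corollary \ref{cor:retract}). These statements follow the pattern of the universality theorems of Kapovich--Millson \cite{KM} and Vakil \cite{Vak}. The formulation by retracts is due to Jelisiejew \cite{Jel}.

Our starting point is \cite[\S5]{LLL}, where the mirrors of the del Pezzo surfaces of degree three and four are described as quotients of the mirrors of $\bP^2$ and $\bP^1\times\bP^1$. These two del Pezzo surfaces can be realized as cyclic covers of $\bP^2$ and $\bP^1\times\bP^1$ branched along an anticanonical curve. We prove a Floer-theoretic version of this relation in every dimension, with any number of branch divisors.

Let $X$ be a toric Fano manifold with toric divisors $D_i$ and primitive ray generators $v_i$, $i\in I$. Fix $r\geq2$ and a partition $I=I_1\sqcup\dots\sqcup I_k$ into nonempty sets, such that each class $\sum_{i\in I_j}D_i$ is nef and divisible by $r$. Put
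\begin{equation}
\label{eq:theta}
\theta_j(x)=\sum_{i\in I_j}x^{v_i}.
\end{equation}

\begin{theorem}[=Theorem \ref{thm:potential}]
\label{main3}
Let $Y\to X$ be the $(\Z/r)^k$-cover branched along general small smoothings of the $k$ divisors $\sum_{i\in I_j}D_i$. Then $Y$ is a Fano manifold, the preimage $L$ of the monotone toric fibre is a monotone Lagrangian torus, and
\[
W_L=\theta_1^r+\dots+\theta_k^r+\mathrm{constant}.
\]
\end{theorem}

\begin{remark}
This is the Laurent polynomial predicted for the toric complete intersection $Y$ by the constructions of Givental \cite{Giv}, Hori--Vafa \cite{HV} and Przyjalkowski (see \cite{CKP}). Powers of superpotentials also appear, in connection with a single smooth divisor, in the work of Tonkonog \cite{Ton} and Diogo--Tonkonog--Vianna--Wu \cite{DTVW}. So the formula is the expected one. We need its coefficients exactly, including signs, and we give a direct proof.
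\end{remark}

Here is how Theorems \ref{main1} and \ref{main2} follow. The whole complete intersection $\{\theta_1=\dots=\theta_k=0\}$ is critical for $W_L$. When $r=2$, the Floer cohomology ring jumps along its singular locus. Given an integral homogeneous polynomial $G$, we take for $X$ a product of projective spaces, with one factor for each monomial of $G$ and one branch divisor for each variable. The Lagrange multipliers at a singular point then become powers of the variables of $G$, and the equations $\theta_j=0$ become $\partial G/\partial u_j=0$. This step combines the Cayley trick with the idea behind the Horn--Kapranov uniformization \cite{Kap}.

\begin{remark}
We do not prove that every $V$ is a component of $\cM(L)$ itself, and we do not know whether this is true. Also, the dimension of $Y$ grows with the complexity of $V$. The theorems say nothing about Fano manifolds of a fixed dimension.
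\end{remark}

Throughout, $\D$ is the closed unit disc, Floer cohomology has coefficients in $\C$, and a Fano manifold carries a K\"ahler form whose class is a positive multiple of $c_1$.

\section{Floer cohomology of monotone Lagrangian tori}
\label{sec:floer}

This section collects the facts from Floer theory that we use. Let $(Y,\omega)$ be a Fano manifold. A Lagrangian torus $L\subset Y$ is \emph{monotone} if the symplectic area on $\rH_2(Y,L;\Z)$ is a positive multiple of the Maslov index $\mu$. We fix an orientation and a spin structure on $L$, and put $\check{T}_L=\Hom(\rH_1(L;\Z),\C^*)$.

\begin{definition}
Let $\beta\in\rH_2(Y,L;\Z)$ have $\mu(\beta)=2$. For a generic compatible almost complex structure $J$ and a generic point $q\in L$, let $n_\beta$ be the signed number of $J$-holomorphic discs of class $\beta$ with a boundary marked point mapped to $q$. The \emph{superpotential} of $L$ is
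\[
W_L=\sum_{\mu(\beta)=2}n_\beta\, x^{\partial\beta}\colon \check{T}_L\to\C .
\]
\end{definition}

Suppose $\partial\beta\neq0$. By monotonicity, no bubbling can occur in the class $\beta$ for any compatible $J$. The usual cobordism argument then shows that $n_\beta$ can be computed from any pair $(J,q)$ for which the discs through $q$ are cut out transversally. We use the sign convention in which the basic discs of a toric fibre count $+1$, for the spin structure given by the torus action \cite{CO}.

\begin{theorem}[{\cite{CO,Cho,BC}; see also \cite[\S4]{She}}]
\label{thm:clifford}
We have $\HF^*(L,\rho)\neq0$ if and only if $\rho$ is a critical point of $W_L$. In that case $\HF^*(L,\rho)$ is isomorphic to the Clifford algebra of a nonzero constant multiple of the Hessian of $W_L$ at $\rho$.
\end{theorem}

The Clifford algebra of a complex quadratic form of rank $l$ has a semisimple quotient of dimension $2^l$ by its radical. Hence
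\begin{equation}
\label{eq:jump}
\cM(L)=\mathrm{Crit}(W_L),\qquad
\cM_k(L)=\{\rho\in\mathrm{Crit}(W_L)\mid \operatorname{rank}\mathrm{Hess}_\rho W_L<k\}.
\end{equation}

Signs will be determined by the following standard property of orientations, whose proof is recalled in Appendix \ref{app}. Let $E$ be a holomorphic vector bundle on $\D$, and let $F$ be a totally real boundary condition with a trivialization. The trivialization orients the determinant line $\det(E,F)$ of the Cauchy--Riemann operator \cite[Chapter 8]{FOOO}.

\begin{lemma}
\label{lem:orientation}
Let $E'\to E$ be a holomorphic bundle map that is an isomorphism away from finitely many interior points, and let $Q$ be the space of sections of its cokernel. Give $Q$ its complex orientation. Then the isomorphism $\det(E,F)\cong\det(E',F)\otimes\det Q$ induced by
\[
0\to \rH^0(E',F)\to\rH^0(E,F)\to Q\to \rH^1(E',F)\to\rH^1(E,F)\to0
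\]
preserves orientations.
\end{lemma}

\section{From toric superpotentials to superpotentials of branched covers}
\label{sec:covers}

In this section we prove Theorem \ref{main3}. Let $X$, $r$ and $I=I_1\sqcup\dots\sqcup I_k$ be as in the introduction. We use the following notation.
\begin{itemize}
\item $n=\dim X$, $N$ is the lattice containing the $v_i$, and $T=\Hom(N,\C^*)$.
\item $X_i$, $i\in I$, are the homogeneous coordinates, and $\mathbf{m}_j=\prod_{i\in I_j}X_i$.
\item $A_j$ is a line bundle with $A_j^{r}\cong\cO(\sum_{i\in I_j}D_i)$. The bundle $A_j^r$ is nef, and so it is globally generated.
\item $\omega_0$ is the K\"ahler form on $X$ obtained by symplectic reduction of $\C^I$ at the level containing $(1,\dots,1)$, and $L_0$ is the image of $\{|X_i|=1\text{ for all }i\}$.
\end{itemize}
Recall from \cite{CO} that $\rH_1(L_0;\Z)=N$ and that $\rH_2(X,L_0;\Z)$ has a basis $\{\beta_i\}$ dual to the divisors $D_i$. The classes $\beta_i$ all have the same positive area, and $\partial\beta_i=v_i$.

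\subsection{The covers and their monotone tori}
Fix a point $q\in L_0$. For each cone of the fan, setting the corresponding homogeneous coordinates of $q$ to zero gives a point of $X$. Choose sections $F_j\in\rH^0(X,A_j^r)$ with the following two properties:
\begin{enumerate}
\item their zero loci are smooth and have normal crossings;
\item no $F_j$ vanishes at any of the finitely many points just described.
\end{enumerate}
By global generation and Bertini's theorem, a general choice will do. Put
\[
s_j=\mathbf{m}_j+\epsilon F_j,\qquad B_j=\{s_j=0\}.
\]
Condition (1) is Zariski open and invariant under scaling, so it holds for the $s_j$ for all but finitely many $\epsilon$. From now on $\epsilon>0$ is small. Define
\[
Y=\{y_j^r=s_j,\ j=1,\dots,k\}\subset A_1\oplus\dots\oplus A_k .
\]
Let $\pi\colon Y\to X$ be the projection. Put $R_j=\{y_j=0\}$, $R=\sum_jR_j$ and $L=\pi^{-1}(L_0)$.

For small $\epsilon$, the sections $\mathbf{m}_j+t\epsilon F_j$, $0\leq t\leq1$, do not vanish on $L_0$. Hence
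\begin{equation}
\label{eq:intersection}
\beta\cdot B_j=\sum_{i\in I_j}\beta\cdot D_i\qquad\text{for all }\beta\in\rH_2(X,L_0;\Z).
\end{equation}

\begin{proposition}
\label{prop:torus}
$Y$ is a connected Fano manifold, and $L$ is a monotone Lagrangian torus for a suitable K\"ahler form, with $\mu(\beta)=2\,\beta\cdot R$. Moreover $\check{T}_L=T/\Gamma$. Here $\Gamma\subset T$ is the group of $k$-tuples $\gamma$ of $r$-th roots of unity, acting by $x^{v_i}\mapsto\gamma_jx^{v_i}$ for $i\in I_j$.
\end{proposition}

\begin{proof}
Since the $B_j$ are smooth with normal crossings, $Y$ is smooth. We have $\sum_jB_j\sim-K_X$ and $\pi^*B_j=rR_j$. The Hurwitz formula gives $-K_Y\sim R$. As $rR\sim\pi^*(-K_X)$ and $\pi$ is finite, $-K_Y$ is ample.

The map $L\to L_0$ is an unramified $(\Z/r)^k$-cover. By \eqref{eq:intersection}, its monodromy along $v_i=\partial\beta_i$ is the $j$-th standard generator when $i\in I_j$. So the monodromy homomorphism $N\to(\Z/r)^k$ is surjective. Thus $L$ is a torus, $Y$ is connected, and $\rH_1(L;\Z)$ is the kernel of this homomorphism. Dualizing gives $\check{T}_L=T/\Gamma$.

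Choose Hermitian metrics on the $A_j$. Let $\chi$ be a smooth function with $\chi(t)=t$ near $0$, which is constant for $t\geq\frac12\min_j\min_L|y_j|^2$. Put
\[
\omega=\pi^*\omega_0+\delta\, dd^c\sum_j\chi(|y_j|^2).
\]
The form $\pi^*\omega_0$ is semipositive. Its kernel at a point is spanned by the $\partial/\partial y_j$ for those $j$ with $y_j=0$ there. On this kernel the corresponding summands add up to a positive definite form. The other summands vanish on it, because near that point they are pulled back from $X$. By compactness, $\omega$ is K\"ahler for small $\delta>0$.

Now $\omega-\pi^*\omega_0$ is the differential of a $1$-form that vanishes near $L$. So $L$ is Lagrangian and $\omega(\beta)=\omega_0(\pi_*\beta)$. By \eqref{eq:intersection}, this is a fixed positive multiple of $\sum_j\pi_*\beta\cdot B_j=r\,\beta\cdot R$.

Finally, the anticanonical section $s_1\cdots s_k$ defines a meromorphic volume form on $X$. Its pullback to $Y$ has a simple pole along $R$ and no zeros. Along $L_0$ the form is close to the toric volume form, which has constant phase. The phase on $L$ is therefore null-homotopic, and $\mu(\beta)=2\,\beta\cdot R$ as in \cite[Lemma 3.1]{Aur}.
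\end{proof}

We give $L$ the orientation and spin structure obtained by pulling back the trivialization of $TL_0$ by the torus action. Functions on $\check{T}_L$ are identified with $\Gamma$-invariant functions on $T$.

\begin{theorem}
\label{thm:potential}
For all sufficiently small $\epsilon>0$ we have $W_L=\theta_1^r+\dots+\theta_k^r+c_0$ for some $c_0\in\Z$.
\end{theorem}

\subsection{Counting the discs}
We use the integrable complex structure on $Y$ and a point $\tilde{q}\in L$ over $q$. Let $\tilde{u}\colon(\D,\partial\D)\to(Y,L)$ be holomorphic of Maslov index two. By Proposition \ref{prop:torus} and positivity of intersections, $\tilde{u}$ meets exactly one of the $R_j$, once and transversally. Put $u=\pi\circ\tilde{u}$ and $a_i=u\cdot D_i\geq0$. By \eqref{eq:intersection},
\begin{equation}
\label{eq:type}
\sum_{i\in I_j}a_i=r,\qquad a_i=0\ \text{ for }i\notin I_j .
\end{equation}
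We call $a=(a_i)$ the \emph{type} of $\tilde{u}$. The boundary class of $\tilde{u}$ is $\sum_ia_iv_i$.

\begin{lemma}
\label{lem:cone}
If $a$ satisfies \eqref{eq:type} and $\sum_ia_iv_i\neq0$, then the $v_i$ with $a_i>0$ span a cone of the fan.
\end{lemma}

\begin{proof}
Otherwise the support of $a$ contains a primitive collection $P$. Consider its primitive relation $\sum_{i\in P}v_i=\sum_lc_lv_l$, where the $c_l$ are positive integers. It defines a nonzero effective curve class of anticanonical degree $|P|-\sum_lc_l$ \cite{Bat}. This degree is positive since $X$ is Fano, and it is divisible by $r$ since $-K_X$ is. As $|P|\leq r$, we must have $|P|=r$ and $\sum_{i\in P}v_i=0$. Then $a$ is the indicator function of $P$, so $\sum_ia_iv_i=0$, a contradiction.
\end{proof}

Fix such an $a$, and a maximal cone $\sigma$ containing the $v_i$ with $a_i>0$. If $\tilde{u}$ has type $a$, then $u$ misses $D_i$ whenever $v_i\notin\sigma$. So $u$ lies in the chart $U_\sigma\cong\C^n$, in which $L_0$ is the unit torus. We regard $\mathbf{m}_l$, $F_l$ and $s_l$ as polynomials on this chart, by setting the remaining homogeneous coordinates equal to $1$.

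The components of $u$ are Blaschke products. If $u(1)=q$, they have the form
\[
b_i(z)=c_i\,\frac{P_i(z)}{\prod_{\alpha}(1-\bar\alpha z)} .
\]
Here $P_i$ is monic of degree $a_i$, its roots $\alpha$ lie in the open disc, and $c_i$ is determined by $u(1)=q$. Let $\mathcal{P}\subset\C^r$ be the open set of all such tuples $P=(P_i)$, with the coefficients as coordinates. Write $u_P$ for the corresponding disc.

Since $a$ is supported in $I_j$, we have $\mathbf{m}_j\circ u_P=e_P\prod_iP_i$. The function $e_P$ is holomorphic and nowhere zero on $\D$, and it depends smoothly on $P$. Let $\Psi_P$ be the Taylor polynomial at $0$, of degree less than $r$, of $(F_j\circ u_P)/e_P$. The corresponding Taylor polynomial of $(s_j\circ u_P)/e_P$ is
\begin{equation}
\label{eq:Phi}
\Phi(P)=\prod_iP_i-z^r+\epsilon\Psi_P .
\end{equation}
This defines a smooth map $\Phi\colon\mathcal{P}\to\C[z]/(z^r)\cong\C^r$.

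\begin{lemma}
\label{lem:reduction}
The discs of type $a$ with a boundary marked point at $\tilde{q}$ are in bijection with the zeros of $\Phi$. At a zero where $d\Phi$ is invertible, the disc is cut out transversally and counts with the sign of $\det d\Phi$.
\end{lemma}

\begin{proof}
Each such disc has a unique parametrization with $\tilde{u}(1)=\tilde{q}$ and $\tilde{u}(0)\in R_j$. Then $s_j\circ u=(y_j\circ\tilde{u})^r$ vanishes to order $r$ at $0$, so $u=u_P$ with $\Phi(P)=0$.

Conversely, suppose that $\Phi(P)=0$. By \eqref{eq:intersection}, the function $s_j\circ u_P$ has a zero of order exactly $r$ at $0$ and no other zero, and $s_l\circ u_P$ has no zeros for $l\neq j$. All these functions therefore have holomorphic $r$-th roots. So $u_P$ has a unique lift with $\tilde{u}(1)=\tilde{q}$.

Next we compare the linearized problems. Let $\mathcal{E}\subset\tilde{u}^*TY$ be the subsheaf of sections that are tangent to $R_j$ at $z=0$. The linearized problem for the parametrized disc is the Cauchy--Riemann operator on $\mathcal{E}$, with boundary values in $TL$, acting on sections that vanish at $z=1$.

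Near $\tilde{u}(0)$ we can use $s_j$ as a coordinate on $X$, and $\pi$ has the form $(y_j,t)\mapsto(y_j^r,t)$. The function $y_j\circ\tilde{u}$ has a simple zero at $0$, and $\pi$ is a local isomorphism along the rest of the disc. So $d\pi$ gives an exact sequence
\begin{equation}
\label{eq:hecke}
0\to\mathcal{E}\to u^*TX\xrightarrow{\ ds_j\ }\cO/(z^r)\to0 .
\end{equation}
On the other hand, multiplication by the $b_i$ gives an exact sequence
\begin{equation}
\label{eq:log}
0\to\cO^{\oplus n}\to u^*TX\to\bigoplus_i\cO/(b_i)\to0 .
\end{equation}
The first term of \eqref{eq:log} has the constant boundary condition $(\mathrm{i}\R)^n$, and our trivialization of $TL_0$ is the constant one on it. Its Cauchy--Riemann operator, on sections vanishing at $1$, is invertible and has sign $+1$.

It follows from \eqref{eq:log} that the operator for $u^*TX$, on sections vanishing at $1$, is surjective, and that its kernel maps isomorphically to $\bigoplus_i\cO/(b_i)$. This kernel is $T_P\mathcal{P}$. The map sends a tangent vector $(\dot{P}_i)$ to the classes of $(b_i/P_i)\dot{P}_i$, so it is complex linear. By Lemma \ref{lem:orientation}, the kernel carries the complex orientation of $\mathcal{P}$.

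Now apply Lemma \ref{lem:orientation} to \eqref{eq:hecke}. The operator for $\mathcal{E}$ is invertible if and only if $ds_j\colon T_P\mathcal{P}\to\cO/(z^r)$ is invertible, and the two have the same sign. At a zero of $\Phi$, the latter map is $d\Phi$ followed by multiplication by the unit $e_P$, which is a complex linear automorphism.

The sign for $\mathcal{E}$ is the sign of the disc, up to a universal factor coming from the automorphisms of the domain. That factor is $+1$, since the same computation with $r=1$ and $\epsilon=0$ gives $+1$ for a basic toric disc.
\end{proof}

\begin{lemma}
\label{lem:count}
For small $\epsilon>0$, the map $\Phi$ has exactly $r!/\prod_ia_i!$ zeros, and $\det d\Phi>0$ at each of them.
\end{lemma}

\begin{proof}
We first locate the zeros. Let $C$ be the maximum of $|F_j|$ on the closed unit polydisc. If $\Phi(P)=0$, then $s_j\circ u_P=z^rh$ with $h$ nowhere zero. On $\partial\D$ we have $|h|\geq1-C\epsilon$, and by the minimum principle the same holds on $\D$. At a root $\alpha$ of some $P_i$ we have $|s_j\circ u_P|\leq C\epsilon$. Therefore
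\begin{equation}
\label{eq:roots}
|\alpha|^r\leq\frac{C\epsilon}{1-C\epsilon}.
\end{equation}

Write $\epsilon=\tau^r$ with $\tau>0$, and $P_i(z)=\tau^{a_i}Q_i(z/\tau)$. By \eqref{eq:roots}, the tuples $Q$ arising from zeros of $\Phi$ stay in a bounded set as $\tau\to0$. We have
\[
\tau^{-r}\Phi(P)(\tau w)=\prod_iQ_i(w)-w^r+\Psi_P(\tau w).
\]
The right hand side is smooth in $(\tau,Q)$ up to and including $\tau=0$. At $\tau=0$ it equals $\prod_iQ_i-w^r+\kappa$, where $\kappa=\Psi_{P^0}(0)$ and $P^0=(z^{a_i})$. The point $u_{P^0}(0)$ is obtained from $q$ by setting the coordinates with $a_i>0$ to zero. So $\kappa\neq0$ by our choice of $F_j$.

The limiting equation is $\prod_iQ_i=w^r-\kappa$. Its solutions correspond to the ways of distributing $r$ distinct roots among the $Q_i$, and there are $r!/\prod_ia_i!$ of them. At a solution the $Q_i$ are pairwise coprime. Hence the derivative
\[
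(\dot{Q}_i)\mapsto\sum_i\dot{Q}_i\prod_{l\neq i}Q_l
\]
is a complex linear isomorphism, and its real determinant is positive. The lemma follows from the implicit function theorem and the boundedness of $Q$, since the rescalings preserve orientations.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:potential}]
There are finitely many types, so one choice of $\epsilon$ works for all of them. By Lemmas \ref{lem:reduction} and \ref{lem:count}, the nonconstant part of $W_L$ is
\[
\sum_{j=1}^k\ \sum_{a}\frac{r!}{\prod_ia_i!}\,x^{\sum_ia_iv_i},
\]
where the inner sum runs over the $a$ that satisfy \eqref{eq:type} and $\sum_ia_iv_i\neq0$. By the multinomial theorem, this is the nonconstant part of $\sum_j\theta_j^r$.
\end{proof}

\begin{ex}
Take $k=1$. For $X=\bP^2$ and $r=3$, the cover is a cubic surface. For $X=\bP^1\times\bP^1$ and $r=2$, it is a del Pezzo surface of degree four. Up to constants, the superpotentials are
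\[
\big(x+y+(xy)^{-1}\big)^3\qquad\text{and}\qquad\big(x+y+x^{-1}+y^{-1}\big)^2 .
\]
In suitable bases of $\rH_1(L;\Z)$, these are the potentials listed for $dP_3$ and $dP_4'$ in \cite[Table 1]{LLL}, again up to constants.
\end{ex}

\section{Critical loci for covers of products of projective spaces}
\label{sec:critical}

In this section we attach a pair $(Y,L)$ to a homogeneous polynomial and determine its jump locus.

\subsection{The Fano manifold of a polynomial}
Let $G\in\Z[u_1,\dots,u_k]$ be a nonzero homogeneous polynomial of degree $M$ that is divisible by $u_1\cdots u_k$. Repeating monomials if necessary, write
\[
G=\sum_{s=1}^{\ell}\varepsilon_s\,u^{m_s},\qquad \varepsilon_s=\pm1,\qquad m_s=(m_{s1},\dots,m_{sk}),\qquad m_{sj}\geq1 .
\]
Put $\U=(\C^*)^k/\C^*$, and let
\[
S_G=\{u\in\U\mid \partial G/\partial u_1=\dots=\partial G/\partial u_k=0\}.
\]
By Euler's identity, $S_G$ is the singular locus of the hypersurface $\{G=0\}\subset\U$.

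Let $X=(\bP^{2M-1})^{\ell}$. Divide the $2M$ homogeneous coordinates of the $s$-th factor into sets $I_{s1},\dots,I_{sk}$ with $|I_{sj}|=2m_{sj}$, and put $I_j=\bigcup_sI_{sj}$. The divisor $\sum_{i\in I_j}D_i$ has multidegree $(2m_{1j},\dots,2m_{\ell j})$, so it is ample and divisible by two. We may therefore apply \S\ref{sec:covers} with $r=2$. We obtain a Fano manifold $Y_G$ of dimension $n=\ell(2M-1)$ and a monotone torus $L_G\subset Y_G$.

Write $x_i=x^{v_i}$. Then
\[
T=\Big\{x\in(\C^*)^I\ \Big|\ \prod_j\prod_{i\in I_{sj}}x_i=1\text{ for every }s\Big\},\qquad \theta_j=\sum_{i\in I_j}x_i ,
\]
and $\Gamma=\{\pm1\}^k$. The map $T\to\check{T}_{L_G}=T/\Gamma$ is \'etale. By Theorem \ref{thm:potential}, the superpotential pulls back to $W=\sum_j\theta_j^2$ up to a constant. Put
\[
Z=\{\theta_1=\dots=\theta_k=0\}\subset T,\qquad H=\{d\theta_1\wedge\dots\wedge d\theta_k=0\}\subset T .
\]

\begin{lemma}
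\label{lem:H}
Let $x\in T$ and $p\in\C^k\setminus\{0\}$. Then $\sum_jp_j\,d\theta_j=0$ at $x$ if and only if all $p_j$ are nonzero and there are $\sigma_1,\dots,\sigma_\ell\in\C^*$ with
\begin{equation}
\label{eq:H}
x_i=\sigma_s/p_j\quad\text{for }i\in I_{sj},\qquad \sigma_s^{2M}=\prod_jp_j^{2m_{sj}} .
\end{equation}
The pair $(\sigma,p)$ is determined by $x$ up to a common scalar. In particular, $H$ is a closed subgroup of $T$ of dimension $k-1$, and it contains $\Gamma$.
\end{lemma}

\begin{proof}
The cotangent space of $T$ is spanned by the forms $d\log x_i$. There is one relation for each $s$, namely that the forms belonging to the $s$-th factor add up to zero. We have
\[
\sum_jp_j\,d\theta_j=\sum_{s,j}\ \sum_{i\in I_{sj}}p_jx_i\,d\log x_i .
\]
This vanishes if and only if $p_jx_i$, for $i\in I_{sj}$, equals a number $\sigma_s$ depending only on $s$.

Every $I_{sj}$ is nonempty. So if one $p_j$ is nonzero, then all $\sigma_s$ are nonzero, and then so are all $p_j$. For the same reason $x$ determines all the ratios $\sigma_s/p_j$. The second equation in \eqref{eq:H} is the condition $x\in T$. Its solutions $(\sigma,p)$ form a closed subgroup of $(\C^*)^{\ell+k}$ of dimension $k$, and $H$ is the quotient of this subgroup by the scalars. Taking $\sigma_s=1$ and $p_j=\pm1$ gives $\Gamma$.
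\end{proof}

\begin{lemma}
\label{lem:crit}
The critical locus of $W$ is the disjoint union of $Z$ and a finite set. At a point $x\in Z$, the Hessian of $W$ has rank less than $k$ if and only if $x\in H$.
\end{lemma}

\begin{proof}
We have $dW=2\sum_j\theta_j\,d\theta_j$, which vanishes on $Z$. The Hessian at a point of $Z$ is $2\sum_j(d\theta_j)^2$. It has rank $k$ if the $d\theta_j$ are independent, and smaller rank otherwise.

Let $x\notin Z$ be a critical point, and apply Lemma \ref{lem:H} with $p_j=\theta_j(x)$. Summing the first equation of \eqref{eq:H} over $I_j$ gives $p_j^2=2\sum_tm_{tj}\sigma_t$. The second equation becomes
\[
\sigma_s^{2M}=\prod_j\Big(2\sum_tm_{tj}\sigma_t\Big)^{m_{sj}},\qquad s=1,\dots,\ell .
\]
The right hand sides are homogeneous of degree $M$. So the solutions $\sigma\in\C^\ell$ form a bounded algebraic set, which must be finite. Each $\sigma$ gives finitely many $p$, and $(\sigma,p)$ determines $x$.
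\end{proof}

The polynomial $G$ enters through the map $\iota\colon\U\to H$ defined by
\[
\sigma_s=\varepsilon_su^{m_s},\qquad p_j=u_j^M .
\]
These satisfy the second equation of \eqref{eq:H}, and they are all homogeneous of degree $M$ in $u$. So $\iota$ is well defined. It is a translate of a group homomorphism, and
\begin{equation}
\label{eq:key}
\theta_j(\iota(u))=\frac{2}{u_j^M}\sum_sm_{sj}\,\varepsilon_su^{m_s}=2\,u_j^{1-M}\,\frac{\partial G}{\partial u_j}.
\end{equation}
Hence $\iota^{-1}(Z)=S_G$.

\begin{proposition}
\label{prop:global}
Assume that the differences $m_s-m_t$ generate the character lattice of $\U$. Then $S_G$ is isomorphic to an open and closed subvariety of $\cM_k(L_G)$.
\end{proposition}

\begin{proof}
The point $\iota(u)$ determines the ratios $\sigma_s/\sigma_t$, hence the values $u^{m_s-m_t}$, hence $u$. So $\iota$ is a closed embedding. Since $\dim\U=\dim H$, its image $H_0$ is a connected component of $H$.

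Suppose that $\gamma H_0=H_0$ for some $\gamma\in\Gamma$. Then $\gamma\cdot\iota(1)=\iota(u)$ for some $u$. This means that $\gamma_j=u^{m_s}/u_j^M$ for all $s$ and $j$. So $u^{m_s}$ does not depend on $s$, which forces $u=1$ in $\U$, and then $\gamma=1$. Therefore $H_0$ maps isomorphically onto a connected component of $H/\Gamma$.

By \eqref{eq:key}, it follows that $S_G\cong Z\cap H_0$ is open and closed in $(Z\cap H)/\Gamma$. By \eqref{eq:jump} and Lemma \ref{lem:crit}, $\cM_k(L_G)$ is the disjoint union of $(Z\cap H)/\Gamma$ and a finite set.
\end{proof}

\begin{proposition}
\label{prop:local}
Let $u^0\in S_G$, normalized by $u^0_1=1$, and let $\rho$ be the image of $\iota(u^0)$ in $T/\Gamma$. Put $c=n-2k+2$. Then $c\geq2$, and the germ of $\cM(L_G)$ at $\rho$ is isomorphic to the germ at $(u^0,0)$ of
\[
\{G(1,u_2,\dots,u_k)+w_1^2+\dots+w_c^2=0\}.
\]
\end{proposition}

\begin{proof}
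Since $G$ vanishes at a point of $\U$, we have $\ell\geq2$. Also $M\geq k$. So $n\geq4k-2$ and $c\geq2$.

Let $x^0=\iota(u^0)$ and $p^0_j=(u_j^0)^M$. Consider the germ at $(x^0,p^0)$ of
\[
h(x,p_2,\dots,p_k)=\theta_1(x)+\sum_{j\geq2}p_j\theta_j(x).
\]
We split off a nondegenerate quadratic form from $h$ in two ways.

First, take $u_2,\dots,u_k$ as local coordinates in place of the $p_j=u_j^M$. By Lemma \ref{lem:H}, $\iota(u)$ is a critical point of $h(\,\cdot\,,p)$. The critical value is $\sum_s2M\sigma_s=2M\,G(1,u_2,\dots,u_k)$. In logarithmic coordinates $t_i$, the Hessian is a direct sum over the factors of $X$. Its $s$-th summand is the restriction of $\sigma_s\sum_it_i^2$ to $\{\sum_it_i=0\}\subset\C^{2M}$, which is nondegenerate. By the Morse lemma with parameters, $h$ is right equivalent to
\begin{equation}
\label{eq:first}
2M\,G(1,u_2,\dots,u_k)+w_1^2+\dots+w_n^2 .
\end{equation}

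Second, by Lemma \ref{lem:H} the only linear relation among the $d\theta_j$ at $x^0$ is $p^0$, and $p_1^0=1$. So $\theta_2,\dots,\theta_k$ can be completed to local coordinates $(\theta_2,\dots,\theta_k,\xi)$ centred at $x^0$, with $\xi\in\C^{n-k+1}$. Write
\[
\theta_1=\varphi(\xi)+\sum_{j\geq2}\theta_j\psi_j(x).
\]
The relation gives $\psi_j(x^0)=-p_j^0$. Then
\begin{equation}
\label{eq:second}
h=\varphi(\xi)+\sum_{j\geq2}\theta_j\cdot(p_j+\psi_j),
\end{equation}
and the functions $\xi$, $\theta_j$ and $p_j+\psi_j$, for $j\geq2$, are coordinates centred at $(x^0,p^0)$.

Comparing \eqref{eq:first} with \eqref{eq:second}, we see that $\varphi$ is stably equivalent to
\[
2M\,G(1,u_2,\dots,u_k)+w_1^2+\dots+w_c^2 .
\]
Both are germs in $n-k+1$ variables. Stably equivalent germs in the same number of variables are right equivalent; this is the uniqueness part of the splitting lemma \cite[\S11.1]{AGV}.

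The germ of $Z$ at $x^0$ is $\{\varphi=0\}$. It is reduced, because the Hessian of $\varphi$ has rank at least two, whereas a germ with a repeated factor has a Hessian of rank at most one. By Lemma \ref{lem:crit}, it is the germ of $\cM(L_G)$ at $\rho$. The constant $2M$ is removed by rescaling the $w_i$.
\end{proof}

\subsection{Proofs of the main theorems}
It remains to choose $G$.

\begin{lemma}
\label{lem:bertini}
Let $V\subsetneq\U$ be a closed subvariety defined over $\Q$. There is a polynomial $G$ as above such that $S_G=V$ and the differences $m_s-m_t$ generate the character lattice of $\U$.
\end{lemma}

\begin{proof}
Choose nonzero forms $g_1,\dots,g_b\in\Q[u_1,\dots,u_k]$ of the same degree whose common zero set in $\U$ is $V$. Consider the linear system spanned by the forms $u_jg_a^2$. Every member is singular along $V$, and the base locus in $\U$ is $V$. By Bertini's theorem, a general member is smooth on $\U\setminus V$.

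If $u^m$ occurs in $g_1^2$, then all the monomials $u^mu_1,\dots,u^mu_k$ occur in a general member. Their ratios generate the character lattice of $\U$. Rational points are Zariski dense in the linear system, so some member with rational coefficients has both properties. Clear its denominators and multiply it by $u_1\cdots u_k$. Neither property is affected.
\end{proof}

\begin{theorem}
\label{thm:global}
The connected components of the jump loci $\cM_k(L)$ of monotone Lagrangian tori in Fano manifolds are, up to isomorphism, exactly the connected very affine varieties defined over $\overline{\Q}$.
\end{theorem}

\begin{proof}
The superpotential has integer coefficients. By \eqref{eq:jump}, $\cM_k(L)$ is a closed subvariety of $\check{T}_L$ defined over $\Q$. Its connected components are therefore very affine and defined over $\overline{\Q}$.

Conversely, let $V$ be connected, very affine and defined over $\overline{\Q}$. Specializing the coefficients of a closed embedding, we may assume that $V\subset(\C^*)^d$ is a closed subvariety defined over a number field $\Q(\alpha)$, with $\alpha\neq0$. Let $V'\subsetneq(\C^*)^{d+1}$ be the union of the Galois conjugates of $V\times\{\alpha\}$. It is defined over $\Q$. The last coordinate separates the conjugates, so $V$ is isomorphic to a connected component of $V'$.

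Take $k=d+2$ and identify $(\C^*)^{d+1}$ with $\U$. By Lemma \ref{lem:bertini} and Proposition \ref{prop:global}, $V'$ is isomorphic to an open and closed subvariety of $\cM_k(L_G)$ for a suitable $G$.
\end{proof}

\begin{theorem}
\label{thm:local}
Let $g\in\Q[z_1,\dots,z_d]$ be nonzero, and let $z_0\in\C^d$ satisfy $g(z_0)=0$ and $dg(z_0)=0$. Then, for some $c\geq2$, the germ of $\{g+w_1^2+\dots+w_c^2=0\}$ at $(z_0,0)$ is isomorphic to a germ of $\cM(L)$, where $L$ is a monotone Lagrangian torus in a Fano manifold.
\end{theorem}

\begin{proof}
After translating by a rational vector, we may assume that $z_0\in(\C^*)^d$. Take $k=d+1$. Homogenize $g$ with the variable $u_1$, clear denominators, and multiply by $u_1\cdots u_k$. Call the result $G$. Then $(1,z_0)\in S_G$, and $G(1,z)=e(z)g(z)$ with $e(z_0)\neq0$. Apply Proposition \ref{prop:local}, and rescale the $w_i$ by a local square root of $e$.
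\end{proof}

The \emph{singular subscheme} of a hypersurface germ is the subspace defined by its equation and the partial derivatives of that equation. It depends only on the isomorphism class of the germ.

\begin{corollary}
\label{cor:retract}
Let $S$ be a scheme of finite type over $\Q$, and let $z_0\in S(\C)$. The analytic germ $(S,z_0)$ is a retract of a germ of the singular subscheme of $\cM(L)$, for some monotone Lagrangian torus $L$ in a Fano manifold.
\end{corollary}

\begin{proof}
We may assume that $S$ is cut out in an affine space by nonzero polynomials $g_1,\dots,g_b\in\Q[z]$, with $b\geq1$. Apply Theorem \ref{thm:local} to $g(z,t)=\sum_at_ag_a(z)$ at the point $(z_0,0)$. The singular subscheme of $\{g+\sum_iw_i^2=0\}$ is defined by
\[
w=0,\qquad g_1=\dots=g_b=0,\qquad \sum_at_a\,\frac{\partial g_a}{\partial z_l}=0\ \text{ for all }l .
\]
The projection to $z$ maps it to $S$, and $z\mapsto(z,0,0)$ is a section of this projection.
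\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:orientation}}
\label{app}

We recall the orientation of $\det(E,F)$ from \cite[Proposition 8.1.4]{FOOO}. The trivialization of $F$ extends to a complex trivialization of $E$ over a collar of $\partial\D$. One deforms the operator to the standard one on the collar, and then pinches a circle in the collar to a point. The result is the trivial pair $(\C^n,\R^n)$ on a disc, joined at a node to a holomorphic bundle on a sphere. The determinant line is oriented by $\R^n$, together with the complex orientations of the index on the sphere and of the fibre at the node.

Choose the collar to be disjoint from the support of the cokernel of $E'\to E$. The two bundles are identified over the collar. So the deformation and the pinching can be carried out for both at once, while $E'\to E$ remains holomorphic with the same cokernel. The isomorphism $\det(E,F)\cong\det(E',F)\otimes\det Q$ varies continuously during this process.

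In the limit, $E'\to E$ is the identity on the disc and at the node. On the sphere it is an injection of holomorphic bundles, whose long exact sequence in cohomology is complex linear. Hence the isomorphism preserves orientations. \qed

\end{document}
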